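\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\title[Complements and minimal log discrepancies]{Complement problem for minimal log discrepancies \linebreak on hyperquotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
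\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{abstract}
We prove Shokurov's conjecture on bounded $\eps$-log canonical complements, in every dimension and with no loss in $\eps$, for hyperquotient pairs, that is, finite quotients of Kawamata log terminal complete intersections with a combination of Cartier divisors as boundary. We also prove it for Fano contractions with a complete intersection Cox ring of bounded dimension. The coefficients belong to a DCC set with rational closure. The main tool is a linear bound for contact loci which is independent of the ideal.
\end{abstract}

\maketitle

\section*{Introduction}
Kawakita in \cite{K13} studied Musta\c{t}\u{a}'s conjecture that a minimal log discrepancy does not change under an ideal-adically small perturbation. He settled the Kawamata log terminal case and, in the purely log terminal case, allowed the variety itself to move. The aim behind this problem is the ACC for minimal log discrepancies. By \cite{S04}, the termination of flips follows from the ACC and the lower semi-continuity, and a proof of the latter has been announced in \cite{L26}. The subject of this paper is a stronger conjecture, which contains both the ACC and Shokurov's index conjecture for the coefficients concerned. We state its monotonic form; see \cite{CH21} for the general one.

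Throughout, $\Gamma\subset[0,1]$ is a set which satisfies the descending chain condition (DCC) and whose closure consists of rational numbers. The set of standard coefficients is an example.

\begin{conjecture*}[Shokurov]
Fix $n$, $\Gamma$ and $\eps>0$. Then there exists a positive integer $N$ with the following property. Let $X\to Z$ be a contraction of Fano type with $\dim X=n$, and $z$ a closed point of $Z$. Let $\Delta$ be a boundary with coefficients in $\Gamma$ such that $-(K_X+\Delta)$ is nef over $Z$ and $\mld_z(X,\Delta)\ge\eps$. Then over a neighbourhood of $z$ there exists $\Delta^+\ge\Delta$ such that
\begin{align*}
N(K_X+\Delta^+)\sim0,\qquad\mld_z(X,\Delta^+)\ge\eps.
\end{align*}
\end{conjecture*}

The analogue for $\eps=0$ is Birkar's theorem \cite{B19}, extended to DCC coefficients in \cite{HLS19}. Bounded Kawamata log terminal complements are obtained in the preprint \cite{O26}. For the applications to minimal log discrepancies, however, it is essential to keep the same $\eps$. This is known for surfaces \cite{CH21}, in the toric setting \cite{A22}, for exceptional singularities \cite{HLS19} and for threefolds when $\eps\ge1$ \cite{HLL22}. We prove it for hyperquotient singularities of arbitrary dimension.

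\begin{theorem*}[full form in Theorems \ref{thm:local} and \ref{thm:relative}]
Fix $n$, $\Gamma$ and $\eps>0$. Then there exists a positive integer $N$ with the following property. Let $x\in X$ be the quotient of an $n$-dimensional klt l.c.i.\ germ $Y$ by a finite group acting freely in codimension one. Let $\Delta=\sum_jb_jD_j$, where $b_j\in\Gamma$ and the effective divisors $D_j$ become Cartier on $Y$. If $\mld_x(X,\Delta)\ge\eps-1/N$, then there exists $\Delta^+\ge\Delta$ such that $N(K_X+\Delta^+)$ is Cartier and $\mld_x(X,\Delta^+)\ge\eps$.
\end{theorem*}

No bound is imposed on the order of the group or on the equations, and the pair may be strictly log canonical. Theorem \ref{thm:relative} is the counterpart for contractions. The ACC and the index conjecture for these pairs follow at once. We also obtain a uniform ideal-adic semi-continuity in which the variety deforms together with the boundary, as in \cite{K13}. Earlier results on the ACC in this direction include those for finitely many exponents on l.c.i.\ varieties \cite{K14}, for smooth threefolds \cite{K23} and for bounded threefolds \cite{CL26}. We do not settle the conjecture for general singularities, since the reduction to a smooth ambient space needs complete intersections.

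The proof has two parts. The first is Theorem \ref{thm:linear}: if some contact locus of an ideal has codimension smaller than a given linear function of its order, then such a locus occurs at an order bounded independently of the ideal. This is a form of the boundedness conjectured by Musta\c{t}\u{a} and Nakamura \cite{MN18}. We fix the coordinates of an arc in the directions in which the locus is wide, and in the remaining directions only terms of bounded degree matter. The latter are treated by weak toroidalisation, which Denef \cite{D13} used in a similar way for $p$-adic problems, and by the specialisation of contact loci as in \cite{EMY03}. In the second part we move twisted arcs along the limit of the finite groups, and read off the complement by the duality of linear programming. The use of closed subgroups of a real torus comes from Lawrence \cite{Lw91} and its toric applications by Borisov \cite{Bo97} and Ambro \cite{A22}.

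The ground field $k$ is algebraically closed of characteristic zero, with a fixed compatible system of primitive roots of unity. Pairs have dimension at least two.

\section{Complement problem}\label{sec:problem}
This section contains the statements and their translation into the language of arcs.

We use the terminology of \cite{KM98}, and write $a_E(X,\Delta)$ for the log discrepancy of a divisor $E$ over a pair $(X,\Delta)$. For a proper morphism $X\to Z$ and a closed point $z\in Z$, we say that $E$ is \textit{over $z$} if its centre lies in the fibre at $z$. The infimum of $a_E(X,\Delta)$ for these $E$ is $\mld_z(X,\Delta)$. It is non-negative and attained if the pair is lc about the fibre, and is $-\infty$ otherwise. A \textit{valuation over $z$} means $v=m\ord_E$ with $E$ over $z$ and $m\in\bZ_{>0}$, and we set $a_v=ma_E$. Ideals with exponents are attached to pairs in the usual way.

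\begin{definition}
Let $y\in Y$ be the germ of a klt l.c.i.\ variety at a closed point, and $G$ a finite group which acts on it freely in codimension one. We call $x\in X=Y/G$ a \textit{hyperquotient singularity}. A \textit{$\Gamma$-boundary} on $X$ is a sum $\Delta=\sum_jb_jD_j$ with $b_j\in\Gamma$ and with effective Weil divisors $D_j$ whose pull-backs to $Y$ are Cartier at $y$.
\end{definition}

\begin{remark}
The condition on $D_j$ is vacuous if $Y$ is factorial. This is the case for quotient singularities, and by Grothendieck's theorem whenever $Y$ is smooth in codimension three.
\end{remark}

The following is our main theorem. It will be proved in Section \ref{sec:quotient}.

\begin{theorem}\label{thm:local}
Fix $n$, $\Gamma$ and a real number $\eps>0$. Then there exists a positive integer $N$ such that\textup{:} if a $\Gamma$-boundary $\Delta$ on an $n$-dimensional hyperquotient singularity $x\in X$ satisfies $\mld_x(X,\Delta)\ge\eps-1/N$, then there exists $\Delta^+\ge\Delta$ with
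\begin{align*}
N(K_X+\Delta^+)\sim0,\qquad\mld_x(X,\Delta^+)\ge\eps.
\end{align*}
\end{theorem}

\begin{corollary}
Consider all $\Gamma$-boundaries $\Delta$ on all $n$-dimensional hyperquotient singularities $x\in X$.
\begin{enumerate}
\item
The numbers $\mld_x(X,\Delta)$ satisfy the ACC.
\item
If $\mld_x(X,\Delta)=\eps>0$, then the index of $K_X+\Delta$ at $x$ is bounded in terms of $n$, $\Gamma$ and $\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
These numbers are at most $2n$ by (\ref{eqn:mld}) and Lemma \ref{lem:adjunction} below. By Theorem \ref{thm:local}, none of them lies in $[\eps-1/N,\eps)$, so they do not increase to any $\eps$. In the second assertion, the effective $\bQ$-Cartier divisor $\Delta^+-\Delta$ has order zero along a divisor which computes $\mld_x(X,\Delta)$. Hence $\Delta^+=\Delta$ about $x$.
\end{proof}

For contractions we consider the following data. Let $Y$ be a normal affine variety with an action of a diagonalisable group $H$, and $y$ a fixed point at which $Y$ is klt and l.c.i. Assume that $Z=\Spec\cO(Y)^H$ has positive dimension, and let $z$ be the image of $y$. Let $X$ be a normal variety projective over $Z$. We call $Y$ a \textit{complete intersection cone} over $X$ if there exists an $H$-torsor $Y^\circ\to X^\circ$ over $Z$ between open subsets of $Y,X$ whose complements have codimension at least two. The spectrum of a Cox ring of $X$ over $Z$ is the typical source of such $Y$. We define $\Gamma$-boundaries on $X$ as before.

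\begin{theorem}\label{thm:relative}
Fix $n$, $\Gamma$ and $\eps>0$. Then there exists a positive integer $N$ such that\textup{:} if $X\to Z\ni z$ has a complete intersection cone of dimension $n$, and if $\Delta$ is a $\Gamma$-boundary with $-(K_X+\Delta)$ semi-ample over $Z$ and $\mld_z(X,\Delta)\ge\eps-1/N$, then over a neighbourhood of $z$ there exists $\Delta^+\ge\Delta$ with
\begin{align*}
N(K_X+\Delta^+)\sim0,\qquad\mld_z(X,\Delta^+)\ge\eps.
\end{align*}
\end{theorem}

It is enough to construct a complement for one divisor at a time.

\begin{lemma}\label{lem:Bertini}
Let $\eta_1,\ldots,\eta_s$ be rational $N$-canonical forms on $X$ such that $\Theta_i:=-N^{-1}\Div\eta_i\ge\Delta$. Suppose that every divisor $E$ over $z$ satisfies $\max_ia_E(X,\Theta_i)\ge\eps$. Then for a general linear combination $\eta$ of the $\eta_i$, the divisor $\Delta^+:=-N^{-1}\Div\eta\ge\Delta$ satisfies $\mld_z(X,\Delta^+)\ge\eps$.
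\end{lemma}

\begin{proof}
Take a log resolution $X'$ of the $\Theta_i$, of the fibre at $z$ and of the linear system spanned by the $\eta_i$. The crepant pull-back of $\Delta^+$ is $\Theta'+N^{-1}L$, where $\Theta'$ is fixed and $L$ is a general member of a free system. We have $a_E(X',\Theta')=\max_ia_E(X,\Theta_i)$ for all $E$. Thus the coefficients of $\Theta'$ are at most one about the fibre and at most $1-\eps$ in the fibre. By Bertini's theorem, $\Theta'+N^{-1}L$ has s.n.c.\ support and the same property.
\end{proof}

\textit{In the rest of this section, $G$ is abelian.} We embed $Y$ equivariantly into a smooth germ $A$ whose dimension $M$ is the embedding dimension of $Y$. Then $G$ contains no reflections of $A$, because it acts freely in codimension one on $Y$. We choose semi-invariant coordinates $x_1,\ldots,x_M$ of $A$, semi-invariant equations $F_1,\ldots,F_p$ of $Y$ with $p=M-\dim Y$, and semi-invariants $f_j\in\cO_A$ which cut out the pull-backs of the $D_j$. Inversion of adjunction \cite{EM04} shows that $(A,F_1\cdots F_p)$ is lc. Since each $F_l$ has order at least two, we have $2p\le M$, that is, $M\le2\dim Y$.

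A non-zero semi-invariant $f$ defines a $\bQ$-Cartier divisor on $A/G$, and we write $(A/G,f^r)$ for the pair with $r$ times this divisor. We treat ideals generated by semi-invariants in the same manner.

Let $\tilde{G}\subset\bQ^M$ be the lattice of all $\theta=(\theta_j)$ such that the diagonal matrix with entries $e^{2\pi\sqrt{-1}\theta_j}$ belongs to $G$. Set $\tilde{G}_+:=\tilde{G}\cap\bQ_{>0}^M$ and $|\theta|:=\sum_j\theta_j$. Set $O:=k[[t]]$. For $\theta\in\tilde{G}_+$, $w\in\bQ$ and an ideal $\fc$ generated by semi-invariants, we consider the cylinder
\begin{align*}
C_\theta(\fc,w):=\{\xi\in O^M\mid\ord_tf(t^{\theta_1}\xi_1,\ldots,t^{\theta_M}\xi_M)\ge w\ \text{for all $f\in\fc$}\}.
\end{align*}
The empty set has codimension $\infty$.

\begin{remark}\label{rmk:cone}
Give the coefficient of $t^i$ in $\xi_j$ the positive weight $\theta_j+i$. The equations of $C_\theta(\fc,w)$ are then homogeneous. Hence every irreducible component of $C_\theta(\fc,w)$, or of an intersection of such loci, contains $\xi=0$.
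\end{remark}

We use the description of log discrepancies by twisted arcs. It is the orbifold version of \cite{ELM04}, given by the transformation rule in \cite{DL02}, \cite{Y06}; see also \cite[Section 4]{NS22}. For finitely many non-zero $\fc_i$ as above and $w_i\in\bQ$, it reads
\begin{align}\label{eqn:ELM}
\min\{a_v(A/G)\mid v\ \text{over $x$},\ v(\fc_i)\ge w_i\ \text{for all $i$}\}=\min_{\theta\in\tilde{G}_+}\Bigl(|\theta|+\codim\bigcap_iC_\theta(\fc_i,w_i)\Bigr).
\end{align}
In particular, for $r>0$,
\begin{align}\label{eqn:mld}
\mld_x(A/G,\fc^r)=\inf_{\theta\in\tilde{G}_+,\ w\in\bQ}\bigl(|\theta|+\codim C_\theta(\fc,w)-rw\bigr).
\end{align}
In both formulae one may restrict $\theta$ to $(0,1]^M$, since adding $m\in\bZ_{\ge0}^M$ to $\theta$ amounts to passing to a subcylinder of $O^M$ of codimension $|m|$.

The next lemma is the precise inversion of adjunction of Nakamura and Shibata \cite{NS22}, \cite{NS26}. We include a proof in our setting.

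\begin{lemma}\label{lem:adjunction}
Let $\Delta=\sum_jb_jD_j$ with $b_j\ge0$ and with $D_j$ cut out by $f_j$. Then
\begin{align*}
\mld_x(X,\Delta)=\mld_x\Bigl(A/G,F_1\cdots F_p\prod_jf_j^{b_j}\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
Let $S=\sum_lS_l$ and $D$ be the divisors on $A/G$ defined by $\prod_lF_l$ and $\prod_jf_j^{b_j}$. Adjunction gives the inequality $\ge$. For the converse we may assume that $(X,\Delta)$ is lc. By \cite{EM04} applied on $A$, the pair $(A/G,S+D)$ is lc. For the same reason $(A/G,S)$ stays lc after adding a small multiple of any effective Cartier divisor which does not contain $X$. Thus every lc centre of $(A/G,S)$ contains $X$.

Take a log resolution of $(A/G,S+D)$ and of $\fm_x$ which is isomorphic at the generic point of $X$. Let $S'_l$ be the strict transform of $S_l$, and $E_i$ the other divisors in the s.n.c.\ configuration. Then $a_{E_i}(A/G,S)>0$, and $\bigcap_lS'_l$ is the strict transform $X'$ of $X$. Since $a_v(A/G,S)\ge\sum_ia_{E_i}(A/G,S)v(E_i)$, there exists a constant $C$ such that all $v$ and $l$ satisfy
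\begin{align}\label{eqn:strict}
v(S'_l)\ge v(F_l)-Ca_v(A/G,S).
\end{align}

Let $E$ compute $\mld_x(A/G,S+D)$. By (\ref{eqn:ELM}) there exists $\theta$ for which the locus with orders at least $\ord_EF_l$, $\ord_Ef_j$ along all $F_l$, $f_j$ has codimension at most $a_E(A/G)-|\theta|$. Raising the order along each $F_l$ by an integer $L$ adds $pL$ equations which vanish at $\xi=0$. By Remark \ref{rmk:cone}, the codimension increases by at most $pL$. Hence (\ref{eqn:ELM}) provides $v$ over $x$ with $v(F_l)\ge L$ and
\begin{align*}
a_v(A/G,S)\le a_E(A/G,S),\qquad a_v(A/G,S+D)\le a_E(A/G,S+D).
\end{align*}
For large $L$, the centre of $v$ lies in $X'$ by (\ref{eqn:strict}). It also lies in some $E_i$ over $x$. Thus $E_i$ meets $X'$, and adjunction yields $a_v(A/G,S+D)\ge a_{E_i}(A/G,S+D)\ge\mld_x(X,\Delta)$.
\end{proof}

We end with the uniform ideal-adic semi-continuity, also proved in Section \ref{sec:quotient}. Here $\fm_x$ is the maximal ideal of $A/G$.

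\begin{theorem}\label{thm:adic}
Fix positive integers $M,q$. Then there exists an integer $L$ with the following property. Let $(X,\Delta)$, $(X',\Delta')$ be pairs on hyperquotient singularities in the same $A/G$ of dimension $M$, given by $F_l,f_j$ and by $F'_l,f'_j$ with the same coefficients $b_j\in q^{-1}\bZ_{\ge0}$. If $F'_l,f'_j$ have the same characters as $F_l,f_j$ and are congruent to them modulo $\fm_x^L\cO_A$, then $\mld_x(X,\Delta)=\mld_x(X',\Delta')$.
\end{theorem}

\section{Smooth case}\label{sec:smooth}
In this section $x=(x_1,\ldots,x_M)$ denotes the coordinates of $\bA^M$. For an ideal $\fa$ in $k[x][[t]]$ and $w\in\bZ_{\ge0}$, we set
\begin{align*}
\Cont^w(\fa):=\{\xi\in O^M\mid f(\xi)\in t^wO\ \text{for all $f\in\fa$}\}.
\end{align*}
It depends only on $\fa$ modulo $t^w$. Our goal is the following bound.

\begin{theorem}\label{thm:linear}
Fix positive integers $M,q$. Then there exists $R$ such that\textup{:} for any $\fa$ and any positive integer $c$, if
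\begin{align}\label{eqn:excess}
q\codim\Cont^w(\fa)\le w-c
\end{align}
holds for some $w$, then it holds for some $w\le Rc$.
\end{theorem}

We begin with arcs in a toroidal family. Let $W,B$ be smooth varieties with s.n.c.\ divisors $\partial W,\partial B$. Let $\varphi\colon W\to B$ and $x\colon W\to\bA^M$ be morphisms such that $\varphi^{-1}(\partial B)\subset\partial W$ and $(\varphi,x)$ is an open immersion of $W\setminus\partial W$ into $B\times\bA^M$. Let $\gamma\in W(O)$ be an arc not contained in $\partial W$, and set $\beta:=\varphi\circ\gamma$. Assume that $\varphi$ is \textit{log smooth} at $\gamma(0)$, that is, $\varphi^*\Omega_B(\log\partial B)$ is a subbundle of $\Omega_W(\log\partial W)$ there.

Let $z_a$, $a\in J$, be local equations of the components of $\partial W$ through $\gamma(0)$. We call $\nu=(\nu_a)$, $\nu_a:=\ord_tz_a(\gamma)$, the \textit{contact vector} of $\gamma$. As a relative logarithmic form, $dx_1\wedge\cdots\wedge dx_M$ is a generator times a monomial in the $z_a$. Its order along $\gamma$ is therefore a linear form $e(\nu)$.

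\begin{lemma}\label{lem:chart}
There exists a smooth $O$-scheme $U$ with irreducible special fibre such that $U(O)$ is a set of arcs over $\beta$ with contact vector $\nu$ which contains $\gamma$, and such that $x$ induces a morphism $\psi\colon U\to\bA^M_O$ with the following properties.
\begin{enumerate}
\item
The Jacobian of $\psi$ has order $e(\nu)$, and for $L>2e(\nu)$ the non-empty fibres of $U(O/t^L)\to(O/t^L)^M$ have dimension $e(\nu)$.
\item
The image $\psi(U(O))$ is an irreducible cylinder of codimension $e(\nu)$.
\end{enumerate}
Finitely many such $U$ cover all arcs over $\beta$ with contact vector $\nu$, provided that $\varphi$ is log smooth along $\varphi^{-1}(\beta(0))$.
\end{lemma}

\begin{proof}
We shrink $W,B$ about $\gamma(0),\beta(0)$. Define $W^\nu\subset W\times\bG_m^J\times\Spec O$ by $z_a=t^{\nu_a}z'_a$. It is smooth over $O$, its generic fibre is that of $(W\setminus\partial W)\times\Spec O$, and $\Omega_{W^\nu/O}$ is the pull-back of $\Omega_W(\log\partial W)$. Define $B^\mu$ likewise from the contact vector $\mu$ of $\beta$. Since the equations of $\partial B$ pull back to units times monomials in the $z_a$, the morphism $\varphi$ induces $W^\nu\to B^\mu$, which is smooth by log smoothness. Take its fibre at the section defined by $\beta$, and remove the components of the special fibre which miss $\gamma$. This is $U$.

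The morphism $\psi$ is an open immersion on the generic fibre, and its Jacobian has order $e=e(\nu)$. For $L>2e$ and $\gamma'\in U(O)$, Hensel's lemma shows that $\psi$ maps the arcs congruent to $\gamma'$ modulo $t^{L-e}$ onto $\psi(\gamma')+t^{L-e}d\psi_{\gamma'}(O^M)$, which contains $\psi(\gamma')+t^LO^M$. As $\psi$ is injective on $U(O)$, the two properties follow as in \cite[Lemma 3.4]{DL99}. The last assertion follows from quasi-compactness.
\end{proof}

The key case of Theorem \ref{thm:linear} is that of arcs in a small ball.

\begin{lemma}\label{lem:ball}
Fix positive integers $M,q,d$. Given $\fa$ and $c\in\bZ_{>0}$, call $(u,w)\in\bZ_{\ge0}^2$ admissible if
\begin{align*}
w\le du,\qquad q\codim\bigl(\Cont^w(\fa)\cap t^uO^M\bigr)\le w-c.
\end{align*}
There exists $R'=R'(M,q,d)$ such that\textup{:} if an admissible pair exists, then one exists with $u\le R'c$.
\end{lemma}

\begin{proof}
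Terms of degree at least $d$ in $x$ do not affect admissibility. Let $s$ be the number of monomials of degree less than $d$. The truncations of the elements of $\fa$ form an $O$-module with $s$ generators. We may thus replace $\fa$ with an $s$-tuple of polynomials of degree less than $d$. Their coefficients form an arc $\beta$ in $\bA^{s^2}$, and we write $\fa_\beta$ for the ideal. By Noetherian induction on a closed subset $B$ of $\bA^{s^2}$, we shall find a constant $R_B$ which works for all $c$ and all arcs $\beta$ in $B$. We may assume that $B$ is irreducible.

Let $f_1,f_2,\ldots$ be those universal polynomials which are not identically zero on $B\times\bA^M$. Weak toroidalisation \cite{AK00}, \cite[Theorem 1.1]{ADK13} provides projective birational morphisms $W\to B\times\bA^M$ and $B'\to B$ from smooth varieties with s.n.c.\ divisors $\partial W,\partial B'$, and a toroidal, hence log smooth, morphism $\varphi\colon W\to B'$ over the projection. Moreover $W\setminus\partial W$ maps isomorphically onto an open subset of $B\times\bA^M$ on which all $x_j$ and $f_l$ are invertible. Fix a non-zero function $g$ on $B\times\bA^M$ which vanishes outside this subset. Fix a closed subset $B_1\subsetneq B$ which contains the image of $\partial B'$, the locus over which $B'\to B$ is not isomorphic, and the points over which $g$ vanishes identically. The induction gives $R_{B_1}\ge1$.

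Let $\beta$ be an arc in $B$, not contained in $B_1$, with an admissible pair $(u,w)$. We lift $\beta$ to $B'$. Every $\xi\in O^M$ with $g(\beta,\xi)\neq0$ lifts to an arc $\gamma$ in $W$ over $\beta$. The orders of $x_j$ and $f_l$ along $\gamma$ are linear forms $x_j(\nu)$ and $f_l(\nu)$ in its contact vector. The codimension of the locus $\ord_tg(\beta,\xi)\ge L$ tends to infinity with $L$, and only finitely many contact vectors occur outside this locus. By Lemma \ref{lem:chart}, a pair $(u,w)$ is therefore admissible if and only if some arc $\gamma$ over $\beta$ has a contact vector $\nu$ with
\begin{align}\label{eqn:system}
w\le du,\qquad x_j(\nu)\ge u,\qquad f_l(\nu)\ge w,\qquad qe(\nu)\le w-c
\end{align}
for all $j,l$. Fix such $\gamma$. We call $a\in J$ \textit{vertical} if the divisor $z_a=0$ maps into $\partial B'$, and \textit{horizontal} otherwise.

\textit{Suppose first that $\nu_a\le dR_{B_1}c$ for all vertical $a$.} Keeping these $\nu_a$ fixed, we regard (\ref{eqn:system}) as a system of linear inequalities in $u,w\ge0$ and the horizontal $\nu_a\ge1$. Its matrix belongs to a finite set determined by $W$, and its constant terms are bounded by a fixed multiple of $c$. Since it has an integral solution, it has one whose entries are bounded by a fixed multiple of $c$ \cite[Theorem 17.1]{Sc86}.

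This solution is realised by an arc over $\beta$. Indeed, let $V$ be the vertical part of $\partial W$. On the fibres at $\gamma(0)$, the kernel of $\Omega_W(\log V)\to\Omega_W(\log\partial W)$ is spanned by the horizontal $dz_a$. Thus these $dz_a$ are independent modulo the subbundle $\varphi^*\Omega_{B'}(\log\partial B')$ of $\Omega_W(\log V)$. If we perform the construction of $U$ in Lemma \ref{lem:chart} with the vertical $z_a$ only, then we obtain a smooth $O$-scheme on which the horizontal $z_a$ are part of a system of \'etale coordinates. By Hensel's lemma, they can be given arbitrary positive orders. This settles the first case.

\textit{Suppose next that $\nu_a>dR_{B_1}c$ for some vertical $a$.} Extend the equations of $\partial W$ to formal coordinates at $\gamma(0)$. For $\lambda\in k$, let $\gamma_\lambda$ be the arc obtained from $\gamma$ by multiplying the single coordinate $z_a(\gamma)$ by $\lambda$. Let $\beta_\lambda$ be its image in $B$, and set
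\begin{align*}
S_\lambda:=\Cont^w(\fa_{\beta_\lambda})\cap t^uO^M.
\end{align*}
At a finite jet level, the $S_\lambda$ form a closed family over $\bA^1$ with the section $x(\gamma_\lambda)$. For $\lambda\neq0$, the arc $\gamma_\lambda$ has contact vector $\nu$, so $S_\lambda$ has codimension at most $e(\nu)$ at $x(\gamma_\lambda)$ by Lemma \ref{lem:chart}. By the upper semi-continuity of fibre dimension, the same holds for $\lambda=0$. Hence $(u,w)$ is admissible for $\beta_0$.

Since $a$ is vertical, $\beta_0$ lies in $B_1$. Thus $\beta_0$ has an admissible pair $(u',w')$ with $u'\le R_{B_1}c$. Then $w'\le du'<\nu_a$, while $\beta\equiv\beta_0$ modulo $t^{\nu_a}$. Hence $(u',w')$ is admissible for $\beta$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:linear}}]
Let $w$ be the least integer which satisfies (\ref{eqn:excess}), and set $e:=\codim\Cont^w(\fa)$. The failure of (\ref{eqn:excess}) for $w-1$ implies $qe>w-1-c$, so
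\begin{align*}
w=qe+c.
\end{align*}
Working modulo $t^w$, we may assume that $\fa$ is generated by finitely many non-zero $f_l\in k[t,x]$. Take a log resolution $W$ of the divisor $t\prod_lf_l=0$ in $\bA^1\times\bA^M$, isomorphic outside this divisor. It is log smooth over $(\bA^1,0)$ along $t=0$. We apply Lemma \ref{lem:chart} to the arc $\beta=t$. As in the preceding proof, we find $\psi\colon U\to\bA^M_O$ such that $\psi(U(O))$ lies in $\Cont^w(\fa)$ and has codimension $e$. We work at a jet level $L>\max\{w,2e\}$, where $U_L:=U(O/t^L)$ is smooth and irreducible.

At a general $\gamma\in U_L$, the image of the differential of $U_L\to(O/t^L)^M$ is the reduction of the submodule $T=d\psi_\gamma(O^M)\subset O^M$ of colength $e$. Choose an element of $T$ with an entry of least order, move that entry to the first place, and repeat on the submodule on which the first entry vanishes. After a permutation of coordinates, this gives a triangular basis
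\begin{align*}
t^{\kappa_j}(0,\ldots,0,1,*,\ldots,*)\qquad(1\le j\le M)
\end{align*}
of $T$, with $1$ in the $j$-th place, $*\in O$, $\kappa_1\le\cdots\le\kappa_M$ and $\sum_j\kappa_j=e$. The permutation and the $\kappa_j$ may be taken to be constant on a dense open subset of $U_L$. Set
\begin{align*}
e_j:=\kappa_1+\cdots+\kappa_j,\qquad c_j:=c+qe_j,
\end{align*}
so that $c_0=c$ and $c_M=w$. We shall prove $w\le R_jc_j$ by descending induction on $j$, with integers $R_j$ which depend only on $M,q$. The case $j=0$ is the theorem.

We take $R_M=1$. Suppose that $w\le R_{j+1}c_{j+1}$. If $q\kappa_{j+1}\le c_j$, then $w\le2R_{j+1}c_j$. Otherwise
\begin{align*}
w\le d\kappa_{j+1},\qquad d:=2qR_{j+1}.
\end{align*}
In this case consider the map $\pi\colon U_L\to(O/t^L)^j$ given by the first $j$ coordinates. By generic smoothness, its image has codimension $e_j$, and a general fibre is smooth with tangent space $\ker d\pi$. The triangular basis shows that the differential of $\psi$ sends $\ker d\pi$ into $t^{\kappa_{j+1}}(O/t^L)^M$ at a general point. Hence $\psi$ is constant modulo $t^{\kappa_{j+1}}$ on each component of a general fibre of $\pi$. By Lemma \ref{lem:chart}, the image of such a component in $(O/t^L)^{M-j}$ has codimension at most $e-e_j$.

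Let $\xi'\in O^j$ be any arc whose jet is general in the image of $\pi$, and $\fa_{\xi'}$ the ideal in the last $M-j$ variables obtained by substituting $\xi'$. We have $q(e-e_j)=w-c_j$. Thus after a translation of $O^{M-j}$, the pair $(\kappa_{j+1},w)$ is admissible for $\fa_{\xi'}$ and $c_j$. Lemma \ref{lem:ball} with $R'=R'(M-j,q,d)$ provides $w'\le dR'c_j$ such that
\begin{align}\label{eqn:fibre}
q\codim\Cont^{w'}(\fa_{\xi'})\le w'-c_j.
\end{align}
For each $w'$, the arcs $\xi'$ which satisfy (\ref{eqn:fibre}) form a cylinder. Finitely many of them cover a cylinder of codimension $e_j$, so one of them has codimension at most $e_j$. For the corresponding $w'$,
\begin{align*}
q\codim\Cont^{w'}(\fa)\le qe_j+w'-c_j=w'-c.
\end{align*}
The minimality of $w$ gives $w\le w'\le dR'c_j$, and the induction is complete.
\end{proof}

\section{Hyperquotient case}\label{sec:quotient}
We return to the notation of Section \ref{sec:problem}. Until Proposition \ref{prp:abelian}, $G$ is a finite abelian group which acts diagonally and without reflections on a smooth germ $A$ of dimension $M$. We write $\chi_f$ for the character of a semi-invariant $f$, and $\chi_A$ for that of $x_1\cdots x_M$.

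\begin{lemma}\label{lem:witness}
Fix $M,q$. Then there exists $w_0$ with the following property. Let $\fc$ be generated by semi-invariants of one character, let $\theta\in\tilde{G}\cap(0,1]^M$ and let $a\ge-1$. If
\begin{align*}
|\theta|+\codim C_\theta(\fc,w)-w/q\le a
\end{align*}
holds for some $w\in\bQ$, then it holds for some $w\in[0,w_0]$.
\end{lemma}

\begin{proof}
There exists $\alpha\in[0,1)$ such that $t^{-\alpha}f(t^{\theta_1}x_1,\ldots,t^{\theta_M}x_M)\in k[x][[t]]$ for all the generators $f$. Let $\fa$ be the ideal generated by these series. We may round $w$ up to $\alpha+w'$ with $w'\in\bZ_{\ge0}$. The inequality then becomes $q\codim\Cont^{w'}(\fa)\le w'-c$, where $c:=\lceil q|\theta|-\alpha-qa\rceil\le q(M+1)$. We take $w'=0$ if $c\le0$, and apply Theorem \ref{thm:linear} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:adic}}]
Set $f:=(F_1\cdots F_p)^q\prod_jf_j^{qb_j}$ and define $f'$ likewise. An element of $\fm_x$ has order at least one along each twisted arc. Hence $C_\theta(f,w)=C_\theta(f',w)$ for $w\le L$. By (\ref{eqn:mld}) and Lemmata \ref{lem:adjunction} and \ref{lem:witness}, any $L\ge w_0$ works.
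\end{proof}

We construct complements on the ambient space first.

\begin{theorem}\label{thm:ambient}
Fix $M,q$ and $\eps>0$. Then there exists a multiple $N\ge2$ of $q$ such that\textup{:} if a non-zero semi-invariant $f$ satisfies
\begin{align}\label{eqn:hypothesis}
\mld_x(A/G,f^{(1-1/N)/q})\ge\eps-1/N,
\end{align}
then there exists a non-zero ideal $\fb$, generated by monomials of degree at most $N^2$ and of character $\chi_A^N\chi_f^{-N/q}$, such that $\mld_x(A/G,f^{1/q}\fb^{1/N})\ge\eps$.
\end{theorem}

We argue by contradiction. Let $(A_i,G_i,f_i)$ be a counterexample for $N_i:=q\cdot i!$. It suffices to find a single $N$ and a single monomial ideal $\fb$ which have the required character and minimal log discrepancy for infinitely many $i$. Indeed, $\fb^{N_i/N}$ then contradicts the choice of $(A_i,G_i,f_i)$ for large $i$. \textit{We pass to subsequences freely}, and regard $f_i$ as a power series in $x_1,\ldots,x_M$.

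By (\ref{eqn:hypothesis}), $(A_i,f_i^{1/(2q)})$ is lc for large $i$, so $f_i$ has order at most $2qM$. We may assume that one monomial $x^{m_0}$ appears in every $f_i$. We define a linear form on $\bR^M$ by
\begin{align*}
\ell(\theta):=|\theta|-\langle m_0,\theta\rangle/q,
\end{align*}
where $|\theta|$ still denotes the sum of the entries.

Let $\Lambda_i\subset\bZ^M$ be the lattice dual to $\tilde{G}_i$. By a diagonal argument, we may assume that each $m\in\bZ^M$ belongs either to almost all $\Lambda_i$ or to finitely many only. The elements of the first kind form a group $\Lambda$. As it is finitely generated, we may assume $\Lambda\subset\Lambda_i$ for all $i$. Set
\begin{align*}
\tilde{G}_\infty:=\{\theta\in\bR^M\mid\langle\Lambda,\theta\rangle\subset\bZ\},\qquad V:=\{\theta\in\bR^M\mid\langle\Lambda,\theta\rangle=0\}.
\end{align*}
The closed group $\tilde{G}_\infty$ contains every $\tilde{G}_i$, and the rational subspace $V$ is open in it. Comparing Fourier coefficients, we see that the Haar probability measure of $\tilde{G}_i/\bZ^M$ converges weakly to that of $\tilde{G}_\infty/\bZ^M$. Thus every point of $\tilde{G}_\infty$ is a limit of points of $\tilde{G}_i$.

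The next lemma says that a twisted contact locus can be moved along $V$, at a cost given by $\ell$.

\begin{lemma}\label{lem:move}
Along a subsequence, let $\theta^i\in(\tilde{G}_i)_+$ converge to $\theta$ and let $w_i\in\bQ$ be bounded. Set
\begin{align*}
a_i:=|\theta^i|+\codim C_{\theta^i}(f_i,w_i)-w_i/q.
\end{align*}
Then $\liminf_ia_i+\ell(\delta)\ge\eps$ for every $\delta\in V$ with $\theta+\delta\in\bR_{\ge0}^M$.
\end{lemma}

\begin{proof}
We may assume that the $a_i$ are finite. For a large $i_0$, the vector $\theta^{i_0}-\theta$ lies in $V$. Moving $\delta$ slightly towards it, we may assume that all entries of $\theta+\delta$ are positive. Approximating $\theta^{i_0}-\theta$ by a rational vector, we also find $\sigma\in V\cap\bZ^M$ such that $\sigma_j>0$ whenever $\theta_j=0$.

Choose $\tau^i\in(\tilde{G}_i)_+$ which converge to $\theta+\delta$. Then $\tau^i-\theta^i\in V$ for large $i$. Set $w'_i:=w_i+\langle m_0,\tau^i-\theta^i\rangle$, which is bounded. We can fix an integer $D$ such that, for large $i$, every $m\in\bZ_{\ge0}^M$ with $|m|>D$ satisfies the following.
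\begin{enumerate}
\item\label{itm:new}
$\langle m,\tau^i\rangle\ge w'_i$.
\item\label{itm:old}
If $\langle m,\theta^i\rangle<w_i$, then $\langle m-m_0,\sigma\rangle>0$.
\end{enumerate}
For (\ref{itm:old}), note that its hypothesis bounds the entries $m_j$ with $\theta_j>0$, and the other entries have positive weight $\sigma_j$.

Let $g_i$ be the sum of the terms of $f_i$ of degree at most $D$. Its exponents $m$ range over a finite set and satisfy $m-m_0\in\Lambda_i$. For large $i$, they therefore satisfy $m-m_0\in\Lambda$. Thus replacing $\theta^i$ with $\tau^i$ just multiplies the value of $g_i$ on a twisted arc by $t^{w'_i-w_i}$. With (\ref{itm:new}), we obtain
\begin{align}\label{eqn:transport}
C_{\tau^i}(f_i,w'_i)=C_{\tau^i}(g_i,w'_i)=C_{\theta^i}(g_i,w_i).
\end{align}

Let $h_i$ be the sum of the terms of $f_i$ with $\langle m,\theta^i\rangle<w_i$, and set
\begin{align*}
h_{i,\lambda}:=\lambda^{-\langle m_0,\sigma\rangle}h_i(\lambda^{\sigma_1}x_1,\ldots,\lambda^{\sigma_M}x_M).
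\end{align*}
By (\ref{itm:old}) this is a polynomial in $\lambda$, and $h_{i,0}$ consists of the terms of $h_i$ of degree at most $D$. The locus $C_{\theta^i}(h_{i,\lambda},w_i)$ is a rescaling of $C_{\theta^i}(f_i,w_i)$ for $\lambda\neq0$, and equals $C_{\theta^i}(g_i,w_i)$ for $\lambda=0$. By Remark \ref{rmk:cone} and the semi-continuity of dimension at $\xi=0$,
\begin{align}\label{eqn:degenerate}
\codim C_{\theta^i}(g_i,w_i)\le\codim C_{\theta^i}(f_i,w_i).
\end{align}
Now (\ref{eqn:mld}), (\ref{eqn:hypothesis}), (\ref{eqn:transport}) and (\ref{eqn:degenerate}) give
\begin{align*}
\eps-\frac{1}{N_i}&\le|\tau^i|+\codim C_{\tau^i}(f_i,w'_i)-\Bigl(1-\frac{1}{N_i}\Bigr)\frac{w'_i}{q}\le a_i+\ell(\tau^i-\theta^i)+\frac{w'_i}{qN_i},
\end{align*}
and the lemma follows by taking the limit.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:ambient}}]
Consider the rational polyhedron
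\begin{align*}
P:=\{\rho\in\bR_{\ge0}^M\mid\langle\rho,\delta\rangle=\ell(\delta)\ \text{for all $\delta\in V$}\}.
\end{align*}
Lemma \ref{lem:move} with $\theta^i=(1,\ldots,1)$ and $w_i=0$ shows that $\ell$ is bounded below, hence non-negative, on the cone $V\cap\bR_{\ge0}^M$. By Farkas' lemma, $P$ is not empty. For $\theta\in\bR_{\ge0}^M$, the duality of linear programming gives
\begin{align}\label{eqn:duality}
\phi(\theta):=\min_{\rho\in P}\langle\rho,\theta\rangle=\max\{-\ell(\delta)\mid\delta\in V,\ \theta+\delta\in\bR_{\ge0}^M\}.
\end{align}
The minimum is attained at a vertex of $P$, so $\phi$ is continuous.

For each vertex $\rho$, the form $\rho-\ell$ lies in $\Lambda\otimes\bQ$. Choose a multiple $N$ of $q$ such that $N\rho\in\bZ^M$ and $N(\rho-\ell)\in\Lambda$ for all vertices $\rho$. Let $\fb$ be generated by these monomials $x^{N\rho}$. They have the required character for every $G_i$, because $\Lambda\subset\Lambda_i$. The ideal $\fc_i:=f_i^{N/q}\fb$ is generated by semi-invariants of character $\chi_A^N$, so all log discrepancies of $(A_i/G_i,\fc_i^{1/N})$ belong to $N^{-1}\bZ$. Let $\eps'\ge0$ be the greatest element of $N^{-1}\bZ$ less than $\eps$. It remains to exclude the case when
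\begin{align*}
\mld_x(A_i/G_i,\fc_i^{1/N})\le\eps'
\end{align*}
for infinitely many $i$.

In this case, (\ref{eqn:mld}) and Lemma \ref{lem:witness} for $M,N$ provide $\vartheta^i\in\tilde{G}_i\cap(0,1]^M$, bounded numbers $u_i$, and irreducible components $Z_i$ of $C_{\vartheta^i}(\fc_i,u_i)$ such that
\begin{align*}
|\vartheta^i|+\codim Z_i-u_i/N\le\eps'.
\end{align*}
Let $m^i\in\bZ_{\ge0}^M$ be the vector of the orders of $\xi_1,\ldots,\xi_M$ at a general point of $Z_i$, and set $\theta^i:=\vartheta^i+m^i$. Since $|m^i|\le\codim Z_i$ is bounded, we may assume that the $\theta^i$ converge to some $\theta$. Along a general twisted arc of $Z_i$, the order of $\fb$ is exactly $N\phi(\theta^i)$. Hence the order of $f_i$ on $Z_i$ is at least
\begin{align*}
w_i:=q\bigl(u_i/N-\phi(\theta^i)\bigr).
\end{align*}
Dividing each $\xi_j$ by $t^{m^i_j}$, we obtain a subcylinder of $C_{\theta^i}(f_i,w_i)$ of codimension $\codim Z_i-|m^i|$. In the notation of Lemma \ref{lem:move}, this means $a_i\le\eps'+\phi(\theta^i)$. Applying the lemma to $\delta$ which attains the maximum in (\ref{eqn:duality}), we get $\eps\le\eps'+\phi(\theta)+\ell(\delta)=\eps'$, which is absurd.
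\end{proof}

We pass to DCC coefficients. We discard the terms $b_jD_j$ with $b_j=0$ or with $f_j$ a unit. If $(X,\Delta)$ is lc, then $\sum_jb_j\le M$ by Lemma \ref{lem:adjunction}. Thus the number $s$ of terms is bounded in terms of $M$ and $\Gamma$. Let $\omega$ denote the generator of $\cO_Y(K_Y)$ given by the residue of $dx_1\wedge\cdots\wedge dx_M/F_1\cdots F_p$.

\begin{proposition}\label{prp:abelian}
Fix $M,s,\Gamma$ and $\eps>0$. Then there exist an integer $N>1/\eps$ and, for each $b\in(\Gamma\setminus\{0\})^s$, a tuple $\bar{b}\in N^{-1}\bZ^s$ with $\bar{b}_j\ge b_j$, which have the following property. Let $\Delta=\sum_{j=1}^sb_jD_j$ be a $\Gamma$-boundary on a hyperquotient singularity $X=Y/G\subset A/G$ with $G$ abelian and $\dim A=M$, and set $\bar{\Delta}:=\sum_j\bar{b}_jD_j$. If $\mld_x(X,\Delta)\ge\eps-1/N$, then there exists an ideal $\fb\subset\cO_A$ such that
\begin{enumerate}
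\item
$\fb$ is generated by monomials of degree at most $N^2$ with the same character as the form $\omega^N/\prod_jf_j^{N\bar{b}_j}$, and
\item
$\fb\cO_Y\neq0$, and $a_v(X,\bar{\Delta})-v(\fb\cO_Y)/N\ge\eps$ for every valuation $v$ over $x\in X$.
\end{enumerate}
Every positive multiple of $N$ has the same property.
\end{proposition}

\begin{proof}
The last assertion follows by raising $\fb$ to a power. The closure $\bar{\Gamma}$ of $\Gamma\setminus\{0\}$ is a compact DCC set of positive rational numbers. For $\bar{b}\in\bar{\Gamma}^s$ with common denominator $q$, let $N(\bar{b})$ be the integer in Theorem \ref{thm:ambient}. By the DCC, the conditions
\begin{align*}
(1-1/N(\bar{b}))\bar{b}_j\le b_j\le\bar{b}_j\qquad(1\le j\le s)
\end{align*}
define a neighbourhood of $\bar{b}$ in $\bar{\Gamma}^s$. Finitely many of them cover $\bar{\Gamma}^s$. To each $b$ we assign one of these finitely many $\bar{b}$ whose neighbourhood contains $b$, and we let $N>1/\eps$ be a common multiple of the $N(\bar{b})$.

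By Lemma \ref{lem:adjunction}, $f:=(F_1\cdots F_p)^q\prod_jf_j^{q\bar{b}_j}$ satisfies (\ref{eqn:hypothesis}) for $N(\bar{b})$. Let $\fb$ be the $N/N(\bar{b})$-th power of the ideal in Theorem \ref{thm:ambient}. It has the first property, and $\mld_x(A/G,f^{1/q}\fb^{1/N})\ge\eps$. In particular $\fb$ does not vanish along $Y$, which is an lc centre of $(A,F_1\cdots F_p)$ unless $Y=A$. The second property follows by adjunction.
\end{proof}

In the two remaining proofs, $N$ denotes an integer which works in Proposition \ref{prp:abelian} for all $M\le2n$ and all possible $s$.

\begin{proof}[Proof of Theorem \textup{\ref{thm:local}}]
Now $G$ is an arbitrary finite group. It acts faithfully on the tangent space of $Y$. By Jordan's theorem, it has a normal abelian subgroup $G_0$ whose index $e$ is at most a constant $J$ depending only on $n$. Choose $G$-semi-invariant generators $\omega$ of $\cO_Y(K_Y)$ and equations $f_j\in\cO_Y$ of the pull-backs of the $D_j$. Let $\chi$ be the character of $\eta:=\omega^N/\prod_jf_j^{N\bar{b}_j}$. For a subgroup $G'\subset G$, let $\cO^{G'}_m$ be the module of functions on $Y$ on which $G'$ acts by $\chi^m$.

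Fix a divisor $E$ over $x$. Take a divisor over $Y$ lying above $E$, and let $g$ generate its inertia group. Let $v$ be the corresponding $g$-invariant extension of $\ord_E$ to the function field of $Y$. Let $C$ be the centraliser of $g$ in $G_0$, and $G'$ the abelian group generated by $C$ and $g$. Then $v$ restricts to the order along a divisor over $Y/G'$, with the same log discrepancy as $E$. Since $Y/G'\to X$ is \'etale in codimension one, the pull-back of $(X,\Delta)$ has minimal log discrepancy at least $\eps-1/N$. Proposition \ref{prp:abelian} provides $h\in\cO^{G'}_1$ with
\begin{align*}
v(h)\le N(a_E(X,\bar{\Delta})-\eps).
\end{align*}
Note that $\bar{\Delta}$ depends on the coefficients $b_j$ but not on $E$.

Decompose $h$ into $G_0$-semi-invariants, and take a component $h_1$ with $v(h_1)\le v(h)$. Its character agrees with $\chi$ on $C$. For $a\in G_0$, the product of the $g^{-i}ag^i$ for $0\le i<e$ lies in $C$, because $g^e\in G_0$. It follows that
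\begin{align*}
h_2:=\prod_{i=0}^{e-1}g^i(h_1)\in\cO^{G_0}_e,\qquad v(h_2)=ev(h_1).
\end{align*}
Let $\sigma_i\in\cO^G_{ei}$ be the $i$-th elementary symmetric function of the $e$ elements $\chi(a)^{-e}a(h_2)$, $a\in G/G_0$. As $h_2$ is a root of the monic polynomial with coefficients $\pm\sigma_i$, some $1\le i\le e$ satisfies $v(\sigma_i)\le iv(h_2)$. Set $m:=(J!)^2$. A power of this $\sigma_i$ is an element $h_3\in\cO^G_m$ with
\begin{align*}
a_E(X,\bar{\Delta})-v(h_3)/(mN)\ge\eps.
\end{align*}

The same inequality holds for one of finitely many generators $h'$ of the $\cO_X$-module $\cO^G_m$, chosen independently of $E$. Each form $\eta^m/h'$ is $G$-invariant, so it descends to an $mN$-canonical form on $X$. Lemma \ref{lem:Bertini} applied to these forms proves the theorem for the integer $mN$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:relative}}]
We choose $A$, $x_j$, $F_l$, $f_j$ to be $H$-equivariant. Every orbit over $z$ has $y$ in its closure. After shrinking $Z$, we may thus assume that these data describe $Y$ and the pull-backs of the $D_j$ globally.

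Let $H_i\subset H$ be the subgroup of $i!$-torsion points. We consider only large $i$, for which $T_i:=H/H_i$ is a torus. Then $y_i\in Y_i:=Y/H_i$ is a hyperquotient singularity, and $Y_i$ is equivariantly birational to $X\times T_i$. We attach the subscript $i$ to the pull-back to $Y_i$ of a divisor on $X$.

Suppose that $K_X+\Theta\sim_\bQ0$. Pluricanonical forms on $X$ correspond to invariant ones on $Y_i$ by multiplication with the invariant volume form of $T_i$. Hence $(Y_i,\Theta_i)$ is crepant birational to the product of $(X,\Theta)$ and a toric pair with its reduced boundary. For a divisorial valuation $v$ of $Y_i$ whose restriction $v_X$ to $X$ is non-trivial, it follows that
\begin{align}\label{eqn:cone}
a_v(Y_i,\Theta_i)\ge a_{v_X}(X,\Theta),
\end{align}
with equality if $v$ is a Gauss extension of $v_X$, that is, monomial in the coordinates of $T_i$.

By semi-ampleness and Bertini's theorem, over a neighbourhood of $z$ there exists $\Theta\ge\Delta$ with $K_X+\Theta\sim_\bQ0$ and $\mld_z(X,\Theta)=\mld_z(X,\Delta)$. Since $\dim Z>0$, a valuation over $y_i$ restricts to a valuation over $z$. Thus (\ref{eqn:cone}) gives $\mld_{y_i}(Y_i,\Delta_i)\ge\eps-1/N$, and Proposition \ref{prp:abelian} applies to each $H_i$. As the degrees of generators are bounded, one ideal $\fb$ serves for infinitely many $i$, and we keep only these $i$. Let $h_1,\ldots,h_r$ be its minimal monomial generators which are non-zero on $Y$. The forms $\omega^N/(h_l\prod_jf_j^{N\bar{b}_j})$ are invariant under all $H_i$, hence under $H$. They descend to $N$-canonical forms $\eta_l$ on $X$, and $\Theta^l:=-N^{-1}\Div\eta_l\ge\Delta$.

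Let $E$ be a divisor over $z$. We claim that $\ord_E$ has a Gauss extension with rational weights which is centred at $y_i$. Fix one $i$, a Gauss extension $v_0$ with integral weights, and generators $u_1,\ldots,u_m$ of the ideal of $y_i$ with $T_i$-weights $\chi_1,\ldots,\chi_m$. We need a rational cocharacter $\rho$ with $v_0(u_j)+\langle\chi_j,\rho\rangle>0$ for all $j$. If none exists, then by the theorem of the alternative there are $a_j\in\bZ_{\ge0}$, not all zero, with $\sum_ja_j\chi_j=0$ and $\sum_ja_jv_0(u_j)\le0$. But then $\prod_ju_j^{a_j}$ is a function on $Z$ which vanishes at $z$, and it has positive order along $E$. This proves the claim.

For all sufficiently large $i$, the Gauss extension $v$ with these weights takes integral values on the function field of $Y_i$, so it is a valuation over $y_i$. The equality in (\ref{eqn:cone}) and Proposition \ref{prp:abelian} give
\begin{align*}
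\max_la_E(X,\Theta^l)=a_v(Y_i,\bar{\Delta}_i)-v(\fb\cO_Y)/N\ge\eps.
\end{align*}
Lemma \ref{lem:Bertini} completes the proof.
\end{proof}

\end{document}
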